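\documentclass[10pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\theoremstyle{plain}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{thm}[lemma]{Theorem}
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{cor}[lemma]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[lemma]{Definition}
\newtheorem{rmk}[lemma]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\D}{\mathcal D}
\newcommand{\GH}{d_{\mathrm{GH}}}
\DeclareMathOperator{\Rm}{Rm}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Vol}{vol}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\tr}{tr}

\title{\sc ancient and eternal ricci flows\\ shaped like polyhedra}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent
By a theorem of Hamilton, a complete eternal Ricci flow with bounded, positive
curvature operator is a steady soliton, provided that its scalar curvature attains a
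maximum in space-time. The proviso is known to be unnecessary on surfaces, and for
noncollapsed flows in dimension three. In this paper we show that it cannot be removed
in any dimension $n\ge3$: there are eternal Ricci flows on $\R^n$, with uniformly
bounded and positive curvature operator, that are not solitons.

The examples come from a general existence theorem. Take any convex polyhedron in
$\R^{n-1}$ that contains no line, and move its faces inwards at speed two. We construct
an ancient Ricci flow with positive curvature operator that stays within a fixed
Gromov--Hausdorff distance of the moving polyhedron. Moreover, every convex body
circumscribed about a ball is the backward limiting shape of an ancient Ricci flow on
$S^n$. The proofs extend the area law behind the `noose' of Giesen and Topping to
higher dimensions.
\end{abstract}

\section{Introduction}

A Ricci flow is \emph{ancient} if it is defined on a time interval $(-\infty,T)$, and
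\emph{eternal} if $T=\infty$. The obvious eternal flows are the steady solitons, which
move by diffeomorphisms. Hamilton deduced a partial converse from his Harnack
inequality.

\begin{thm}[{\cite{Ham93}}]\label{thm:ham}
A complete, simply connected, eternal Ricci flow with uniformly bounded and positive
curvature operator, whose scalar curvature attains its supremum over space and time, is
a steady gradient soliton.
\end{thm}

One would like to know whether the supremum really has to be attained. This is part of
the problem of classifying ancient flows; see \cite[Chapter 9]{CLN06} for background.
On surfaces the hypothesis can be dropped, by work of Daskalopoulos--Sesum \cite{DS06}
and Chu \cite{Chu07}, and the flow is the cigar. In dimension three it can be dropped
if the flow is $\kappa$-noncollapsed at all scales, by work of Brendle \cite{Bre20},
and the flow is the Bryant soliton. Without noncollapsing there are further positively
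curved eternal flows, namely the flying wings of Lai \cite{Lai24}, but these are again
solitons. Our first result settles the question negatively in all dimensions above two.

\begin{thm}\label{thm:eternal}
For every $n\ge3$ there is a complete Ricci flow $(g(t))_{t\in\R}$ on $\R^n$, with
positive curvature operator and $\sup_{\R^n\times\R}|\Rm|<\infty$, whose time slices
are not all isometric. In particular, it is not a steady soliton.
\end{thm}

We obtain this flow by prescribing its shape at all times. Throughout, $n=m+1\ge3$.
Given unit vectors $\nu_1,\dots,\nu_k\in\R^m$ and numbers $h_1,\dots,h_k\in\R$, put
\begin{equation}\label{eq:poly}
\ell_i(x,t)=h_i-x\cdot\nu_i-2t,\qquad \ell=\min_i\ell_i,\qquad
P_t=\{x\in\R^m:\ell(x,t)\ge0\}.
\end{equation}
Thus $P_t$ is a convex polyhedron, possibly unbounded, whose faces move inwards at
speed two. Let $T_P=\sup\{t:P_t\ne\emptyset\}\in(-\infty,\infty]$. We write $\GH$ for
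the unpointed Gromov--Hausdorff distance.

\begin{thm}\label{thm:poly}
Suppose that $\nu_1,\dots,\nu_k$ span $\R^m$. There is $C<\infty$, depending only on
these vectors, with the following property. For all $h_1,\dots,h_k\in\R$ there is a
complete Ricci flow $(M^n,g(t))$, $t\in(-\infty,T_P-C)$, such that at every time
\begin{enumerate}
\item[(i)] the curvature operator is positive and $|\Rm|\le C$;
\item[(ii)] $\GH\bigl((M,g(t)),P_t\bigr)\le C$.
\end{enumerate}
The manifold $M$ is diffeomorphic to $S^n$ if the $P_t$ are bounded, and to $\R^n$
otherwise.
\end{thm}

No symmetry is required of the polyhedron, and no rescaling is involved in (ii). Our
estimates are also uniform enough to allow infinitely many faces.

\begin{thm}\label{thm:body}
Let $\mathcal N$ be any set of unit vectors in $\R^m$ for which
\[ Q=\{x\in\R^m: x\cdot\nu\le2\text{ for all }\nu\in\mathcal N\} \]
is bounded. Then there is an ancient Ricci flow $g(t)$ on $S^n$, with positive
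curvature operator, such that $(S^n,t^{-2}g(t))\to Q$ in the Gromov--Hausdorff sense as
$t\to-\infty$.
\end{thm}

On $S^3$, for instance, $\mathcal N$ can be any closed subset of the circle that does
not lie in a closed half circle, such as a Cantor set. Since $Q$ determines such a set
$\mathcal N$, we obtain an infinite-dimensional family of geometrically distinct
ancient flows. The positively curved ancient flows on $S^3$ known to us previously all
have cohomogeneity at most one. They are the round sphere and Perelman's solution,
which are the only noncollapsed ones \cite{BDS21}, members of Fateev's family
\cite{Fat96,BKN12}, and the $O(2)\times O(n-1)$-invariant `pancake' of Bourni,
Buttsworth, Lafuente and Langford \cite{BBLL23}, which exists on every $S^n$.

The pancake and the flying wings are the closest earlier Ricci flows to ours. The
expectation of polyhedral solutions comes from mean curvature flow. There Bourni,
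Langford and Tinaglia \cite{BLT22} constructed convex ancient solutions out of a large
class of circumscribed polytopes, and disproved White's conjecture that convex eternal
solutions translate. Ricci flow has no ambient space in which to compare solutions, and
we take a different route.

Our underlying idea is that of Giesen and Topping \cite{GT13}. They control a long thin
capped cylinder with cigar barriers and with a `noose', a loop whose enclosed area
falls at the exact rate $4\pi$. We split this law into two inequalities that remain
true in higher dimensions. One of them is a relative of the estimates of Hamilton
\cite{Ham99} and Perelman \cite{Per03} for minimal discs. The other rests on a gradient
bound in the style of Modica \cite{Mod85}. The device of smoothing a minimum of planar
fronts, and correcting it near the corners, is familiar from reaction-diffusion
equations \cite{NT05}.

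\begin{rmk}
Our flows are collapsed at large scales, so they do not conflict with
\cite{Bre20,BDS21}. We do not claim that a flow is determined by its polyhedron, nor
that every collapsed ancient flow arises in this way.
\end{rmk}

\section{Strategy of the proof}\label{sec:strategy}

Picture the product of a very large polyhedron with a circle of length $2\pi$, and let
the circle close up smoothly over the boundary of the polyhedron. Near a face this
looks like a cigar times $\R^{m-1}$. The cigar consumes area at the rate $4\pi$, so the
face should advance at speed two. We start such a flow at a time $t_0$ and let
$t_0\to-\infty$. The difficulty is to locate the faces with an error that does not grow
with $|t_0|$. Even an error of order $\log|t_0|$ would tell us nothing about the limit.

On a surface, \cite[Proposition 4.1]{GT13} gives an exact law: if a loop moves by
double-speed curve shortening flow inside a Ricci flow, then the disc that it bounds
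loses area at the rate $4\pi$. Suppose that the surface is rotationally symmetric, and
let $A$ be the area enclosed by the circle through a given point. If this circle has
geodesic curvature $\kappa$, then $\Delta A=2\kappa|\nabla A|$, so the law reads
\[ \Box A=-4\pi,\qquad\text{where }\Box=\partial_t-\Delta_{g(t)}. \]

In higher dimensions a circle does not enclose an area, and we use two substitutes. The
first, $2\pi\mu$, is the least area of a rotationally symmetric disc spanning the
circle. The second, $2\pi\alpha$, is the area that a circle of the same length would
enclose on the cigar. We will see that $\alpha\le\mu$, and that each obeys one half of
the law. The area $2\pi\mu$ falls at least at the rate $4\pi$, up to a negligible
boundary term (Section \ref{sec:noose}). On the other hand,
$\Box(2\pi\alpha)\ge-4\pi$ (Section \ref{sec:barriers}).

To exploit the second inequality we let the coordinates on $\R^m$ evolve by the heat
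equation, and compare $\alpha$ with a smoothed version of $\ell$. Smoothing costs a
little at the corners. However, the smoothed function has slope less than one there,
and the nonlinearity in the equation for $\alpha$ repays the cost. As a result
$\alpha$, $\mu$ and $\ell$ agree up to a constant throughout the interior, however long
the flow has run. Convexity then controls the rest of the manifold (Section
\ref{sec:long}), and we can take limits (Section \ref{sec:limit}).

\section{Construction}\label{sec:construction}

In Sections \ref{sec:construction} to \ref{sec:long} we fix a finite family
\eqref{eq:poly} for which the $P_t$ are bounded. Set $\lambda=\frac1{20}$ and
\[ \varphi=-\frac1\lambda\log\sum_i e^{-\lambda\ell_i}\le\ell,\qquad
w_i=e^{\lambda(\varphi-\ell_i)},\qquad
q=\frac12\sum_{i,j}w_iw_j|\nu_i-\nu_j|^2 . \]
The weights $w_i$ are positive, independent of $t$, and sum to one. In particular
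$q>0$. Writing $D$ for the derivative on $\R^m$, we have $D\varphi=-\sum w_i\nu_i$ and
$D^2\varphi=-\lambda(\sum w_i\nu_i\otimes\nu_i-D\varphi\otimes D\varphi)$. Hence
\begin{equation}\label{eq:phi}
\partial_t\varphi=-2,\qquad |D\varphi|^2=1-q,\qquad D^2\varphi\le0,\qquad
\tr D^2\varphi=-\lambda q.
\end{equation}

\begin{defn}
Let $N\ge1$ and $T\in\R$. The family is \emph{$(N,T)$-admissible} if $P_T\neq\emptyset$,
$\ell-\varphi\le N$ everywhere, and
\begin{equation}\label{eq:hoffman}
\dist(x,P_t)\le N\max\{0,-\ell(x,t)\}\qquad\text{for all $x\in\R^m$ and $t\le T$.}
\end{equation}
\end{defn}

We assume this from now on. Since $\{\ell(\cdot,t)\ge d\}=P_{t+d/2}$, it follows that
\begin{equation}\label{eq:hoffman2}
\dist\bigl(x,\{\ell(\cdot,t)\ge d\}\bigr)\le N\max\{0,d-\ell(x,t)\}
\qquad\text{whenever }t+\tfrac d2\le T.
\end{equation}

The cigar $ds^2+\tanh^2\!s\,d\theta^2$ embeds isometrically in $\R^2\times\R$ as the
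graph of $y\mapsto Z(|y|)$ over the unit disc, where $|y|=\tanh s$ and
\[ Z(0)=0,\qquad Z'(a)=\frac{a\sqrt{2-a^2}}{1-a^2}. \]
The function $y\mapsto Z(|y|)$ is smooth and convex. Along the cigar
$dZ/ds=(1-\cosh^{-4}s)^{1/2}$ lies between $\tanh s$ and $1$, so
\begin{equation}\label{eq:Z}
\log\cosh s\le Z\le s\le\log\cosh s+\log2 .
\end{equation}

\begin{defn}
For $t_0\le T-N$, let
\[ M=\{(x,y)\in\R^m\times\R^2:|y|<1,\ Z(|y|)=\varphi(x,t_0)\}, \]
with the induced metric $g(t_0)$. The \emph{polyhedral flow} is the maximal Ricci flow
$g(t)$ starting from this metric at time $t_0$. Its \emph{axis} is
$\Gamma=M\cap\{y=0\}$, and the \emph{label} of $p=(x,y)\in M$ is $x(p)=x$.
\end{defn}

The convex function $Z(|y|)-\varphi(x,t_0)$ has compact sublevel sets and is negative
on $P_T\times\{0\}$. So $M$ is a smooth convex hypersurface, diffeomorphic to $S^n$.
Its curvature operator is nonnegative, and remains so under the flow \cite{Ham86}. In
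particular $|\Rm|\le R$, and $g(t)$ is nonincreasing in $t$.

The flow is invariant under the action of $O(2)$ on $y$. Let
$\Omega=\{\varphi(\cdot,t_0)>0\}$. On $M\setminus\Gamma=\Omega\times S^1$ the flow is
therefore a warped product
\[ g(t)=g_\Omega(t)+a^2d\theta^2. \]
The functions $a^2=|\partial_\theta|^2$ and
$|\nabla a|^2=\frac12|\nabla\partial_\theta|^2$ are smooth on $M$, with $a=0$ and
$|\nabla a|^2=1$ on $\Gamma$. We call vectors orthogonal to
$e_\theta=a^{-1}\partial_\theta$ \emph{horizontal}. The curvature operator preserves
the subspace $e_\theta\wedge e_\theta^\perp$, and for horizontal unit vectors $v$ the
sectional curvature is
\begin{equation}\label{eq:sec}
K(v,e_\theta)=-a^{-1}\nabla^2a(v,v).
\end{equation}
Thus $a$ is concave along horizontal geodesics in $M\setminus\Gamma$. Summing
\eqref{eq:sec} over a horizontal frame gives
$\Ric(e_\theta,e_\theta)=-\Delta\log a$, where $\Delta$ is the Laplacian of $M$.
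Therefore
\begin{equation}\label{eq:loga}
\Box\log a=0\qquad\text{on }M\setminus\Gamma.
\end{equation}
Since $a$ is nonincreasing in time, $a<1$ always, and we may define the smooth function
\[ \alpha=-\tfrac12\log(1-a^2)\ge0. \]
On the cigar $\alpha=\log\cosh s$, and $2\pi\alpha$ is the area enclosed by the circle
of length $2\pi a$.

\begin{lemma}[\textsf{Properties of the initial metric}]\label{lem:initial}
At time $t_0$, writing $\varphi=\varphi(x,t_0)$, we have
\begin{enumerate}
\item[(i)] $|\nabla a|\le1-a^2$;
\item[(ii)] $\varphi-\log2\le\alpha\le\varphi$;
\item[(iii)] $d(p,p')\le|x(p)-x(p')|+6$ for all $p,p'\in M$;
\item[(iv)] $R+|\nabla^2x|^2+\bigl|g-(|dx|^2+d\theta^2)\bigr|\le C(n)e^{-2\varphi}$
wherever $\varphi\ge1$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $F$ be the inverse of $Z|_{[0,1)}$, and $f=F(\varphi)$. Then $M=\{|y|=f(x)\}$,
$a=f$ and $g=|dx|^2+df^2+f^2d\theta^2$. Since $|D\varphi|\le1$,
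\[ |\nabla a|^2=\frac{|Df|^2}{1+|Df|^2}\le\frac{F'^2}{1+F'^2}=(1-a^2)^2, \]
which is (i). Part (ii) is \eqref{eq:Z}. The function $f$ is concave with values in
$[0,1]$, so its total variation along a segment is at most $2$. Lifting a segment and
then following a circle for length at most $\pi$ gives (iii).

Where $\varphi\ge1$, part (ii) shows that $f$ is bounded away from zero and that
$1-f^2\le4e^{-2\varphi}$. The formula for $Z'$ and \eqref{eq:phi} then give
$|Df|+|D^2f|\le Ce^{-2\varphi}$. So one principal curvature of $M$ is bounded, while
the other principal curvatures and the $\R^m$-component of the unit normal are
$O(e^{-2\varphi})$. This implies (iv).
\end{proof}

Finally, let $X(\cdot,t):M\to\R^m$ solve $\Box X=0$ with $X(\cdot,t_0)=x$. This map is
$O(2)$-invariant. Along any Ricci flow we have the Bochner formula
\begin{equation}\label{eq:bochner}
\Box|\nabla u|^2=-2|\nabla^2u|^2+2\langle\nabla u,\nabla\Box u\rangle .
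\end{equation}
Applying it to $u=v\cdot X$ for unit vectors $v\in\R^m$, we see that $X(\cdot,t)$ is
$1$-Lipschitz at all times. Equivalently, the matrix
$G^{ij}=\langle\nabla X_i,\nabla X_j\rangle$ satisfies $0\le G\le I$. For a smooth
function $\beta$ on $\R^m\times\R$,
\begin{equation}\label{eq:chain}
\Box\bigl(\beta(X,t)\bigr)=\partial_t\beta-\tr_GD^2\beta,
\qquad\text{where }\tr_GD^2\beta=G^{ij}D_iD_j\beta.
\end{equation}
We define the \emph{depth} by $\rho(p,t)=\varphi(X(p,t),t)$. By \eqref{eq:phi},
\begin{equation}\label{eq:rho}
|\nabla\rho|\le1,\qquad \Box\rho\le-2+\lambda q\le-2+\lambda.
\end{equation}
All statements in the next two sections concern times at which the flow exists.

\section{Area estimate using the noose}\label{sec:noose}

For $p\in M$ define
\[ \mu(p,t)=\inf_\gamma\int_\gamma a\,d\sigma, \]
where $\gamma$ runs over paths from $p$ to $\Gamma$ and $d\sigma$ is arclength at time
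$t$. If $\gamma$ is horizontal, then rotating it sweeps out a disc of area
$2\pi\int_\gamma a\,d\sigma$. The boundary of this disc, which is the circle through
$p$, is our noose.

\begin{prop}\label{prop:noose}
For $p\notin\Gamma$,
\[ \mu(p,t)\le\mu(p,t_0)-2(t-t_0)+2\int_{t_0}^t|\nabla a|(p,\tau)\,d\tau. \]
\end{prop}

The last term bounds the boundary term in the Gauss--Bonnet formula, which
\cite{GT13} cancel by moving the noose with double-speed curve shortening flow. Our
nooses will be so nearly geodesic that we can leave them at rest.

\begin{proof}
Fix a compact time interval. For small $\varepsilon>0$ let $\mu_\varepsilon(t)$ be the
distance from $x(p)$ to $\{a\le\varepsilon\}$ in $(\Omega,a^2g_\Omega)$. As
$\varepsilon\to0$ these sets shrink to the axis uniformly in time. So
$\mu_\varepsilon\to\mu(p,\cdot)$, and $|\nabla a|\ge1-o(1)$ on $\{a=\varepsilon\}$.
Because $a$ and $g$ are nonincreasing in time, the sets $\{a\le\varepsilon\}$ grow and
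$\mu_\varepsilon$ is nonincreasing.

At a given time, $\mu_\varepsilon$ is realised by a geodesic $\gamma$ of $a^2g_\Omega$
that meets $\{a=\varepsilon\}$ orthogonally. Parametrise it by $g$-arclength, with unit
tangent $v$. Then $\nabla_vv=(\nabla\log a)^\perp$, so by \eqref{eq:sec},
\[ (a\circ\gamma)''=\nabla^2a(v,v)+a^{-1}|(\nabla a)^\perp|^2\ge-aK(v,e_\theta). \]
We keep $\gamma$ as a competitor at later times. As all sectional curvatures are
nonnegative, the upper right derivative of $\mu_\varepsilon$ is at most
\begin{align*}
-\int_\gamma a\bigl(\Ric(v,v)+\Ric(e_\theta,e_\theta)\bigr)d\sigma
&\le-2\int_\gamma aK(v,e_\theta)\,d\sigma
\le2\int_\gamma(a\circ\gamma)''d\sigma\\
&\le-2+o(1)+2|\nabla a|(p,t).
\end{align*}
Since $\mu_\varepsilon$ is nonincreasing we may integrate this inequality, and then let
$\varepsilon\to0$.
\end{proof}

\section{Barriers}\label{sec:barriers}

\subsection{Comparison with the cigar}

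The identity $|\nabla a|=1-a^2$ holds on the cigar. As an inequality it is preserved by
the flow, and this gives the other half of the area law.

\begin{lemma}[\textsf{Gradient bound}]\label{lem:gradient}
The function $b=|\nabla a|^2/(1-a^2)^2$ satisfies $b\le1$. Moreover,
\begin{equation}\label{eq:alpha}
\Box\alpha=-2b,\qquad|\nabla\alpha|^2=a^2b=(1-e^{-2\alpha})\,b,\qquad\alpha\le\mu.
\end{equation}
\end{lemma}

\begin{proof}
Away from $\Gamma$ write $a=\tanh s$, so that $b=|\nabla s|^2$. Equation
\eqref{eq:loga} becomes $\Box s=-2\coth(2s)\,b$. By \eqref{eq:bochner},
\[ \Box b=-2|\nabla^2s|^2+\frac{8b^2}{\sinh^2(2s)}
-4\coth(2s)\langle\nabla s,\nabla b\rangle. \]
Now $\nabla^2s(e_\theta,e_\theta)=\langle\nabla\log a,\nabla s\rangle=2b/\sinh(2s)$, so
the first two terms have nonpositive sum. We have $b=1$ on $\Gamma$, and $b\le1$
initially by Lemma \ref{lem:initial}(i). The maximum principle gives $b\le1$.

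Since $\alpha=\log\cosh s$, we have $\nabla\alpha=a\nabla s$ and
\[ \Box\alpha=-\bigl(2\tanh s\,\coth(2s)+\cosh^{-2}s\bigr)b=-2b. \]
The first two identities in \eqref{eq:alpha} extend to $\Gamma$ by continuity. Finally
$|\nabla\alpha|\le a$ and $\alpha|_\Gamma=0$, so $\alpha\le\mu$.
\end{proof}

The next lemma keeps the faces from advancing too fast. Its constant depends neither on
the elapsed time nor on the polyhedron.

\begin{lemma}[\textsf{Polyhedral barrier}]\label{lem:barrier}
We have $\alpha\ge\rho-2$ at all points and times.
\end{lemma}

\begin{proof}
On $\R^m\times\R$ define
\[ E=\sqrt q\,e^{1-\varphi},\qquad\beta=\varphi-1-E. \]
It suffices to show that $\alpha>\beta(X,t)$. Indeed $E\le1$ where $\varphi\ge1$, and
where $\rho<1$ the assertion follows from $\alpha\ge0$.

We have $|D\log w_i|\le2\lambda$ and $D^2\log w_i=\lambda D^2\varphi\le0$. Since $q$ is
a combination of the products $w_iw_j$ with constant nonnegative coefficients,
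\[ |D\log q|\le4\lambda,\qquad
\tr_GD^2\log q\le q^{-1}\tr_GD^2q\le16\lambda^2 . \]
Together with \eqref{eq:phi} and $\lambda=\frac1{20}$, this gives
\[ \partial_tE=2E,\qquad |DE|\le(1+2\lambda)E,\qquad
\tr_GD^2E\le\bigl((1+2\lambda)^2+8\lambda^2+\lambda\bigr)E\le\tfrac32E. \]
By \eqref{eq:chain}, therefore,
\[ \Box\bigl(\beta(X,t)\bigr)\le-2+\lambda q-\tfrac12E. \]

Initially $\alpha>\beta(X,t)$, by Lemma \ref{lem:initial}(ii). Suppose that equality
occurs somewhere, and consider such a point at the first such time. There the two
functions have the same gradient, and $\Box\alpha\le\Box(\beta(X,t))$. By
\eqref{eq:alpha}, the latter implies
\begin{equation}\label{eq:touch}
2(1-b)+\tfrac12E\le\lambda q.
\end{equation}
As $b\le1$, we deduce that $E\le2\lambda q\le\frac1{10}$. At the touching point this
yields
\[ e^{-2\alpha}=e^{-2\beta}=\frac{E^2}{q}\,e^{2E}\le5\lambda^2q=\frac q{80} \]
and
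\[ |\nabla\alpha|\le|D\beta|\le\sqrt{1-q}+3\lambda q\le1-\frac{7q}{20}. \]
The second identity in \eqref{eq:alpha} now shows that
\[ b\le\frac{1-7q/20}{1-q/80}\le1-\frac q3. \]
Since $q>0$, this contradicts \eqref{eq:touch}.
\end{proof}

\subsection{Bounding the curvature in the interior}

Proposition \ref{prop:noose} follows fixed points of $M$, whereas Lemma
\ref{lem:barrier} uses the coordinates $X$. To combine them, we show that $X$ hardly
moves in the interior. Put
\[ W=R+|\nabla^2X|^2. \]
We have $\Box R=2|\Ric|^2$. The Hessian of a solution of the heat equation solves the
Lichnerowicz heat equation \cite[Chapter 2]{CLN06}, so
\begin{equation}\label{eq:hess}
\Box|\nabla^2X_i|^2\le-2|\nabla^3X_i|^2+C(n)|\Rm|\,|\nabla^2X_i|^2 .
\end{equation}
Hence $\Box W\le C_1W^2$ with $C_1=C_1(n)$. Fix $\varepsilon=\varepsilon(n)>0$ such that
$C_1e\varepsilon\le\frac12$ and $ne\varepsilon\le10^{-4}$.

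\begin{lemma}[\textsf{Almost flat interior}]\label{lem:flat}
There is $L=L(n,N)\ge2N+11$ such that for $t_0\le t\le T-L$, on the set
\[ \D_t=\{p\in M:\varphi(x(p),t)\ge L\} \]
we have
\begin{equation}\label{eq:flat}
W\le\varepsilon e^{L+1-\varphi(x,t)},\qquad|X-x|\le\tfrac1{100},\qquad
d\!\Vol_{g(t)}\ge\tfrac12\,d\!\Vol_{g(t_0)}.
\end{equation}
Moreover, on $\D_{t_0}$ the metric $g(t_0)$ is $1.01$-bi-Lipschitz to
$|dx|^2+d\theta^2$.
\end{lemma}

\begin{proof}
For large $L$, Lemma \ref{lem:initial}(iv) gives the last assertion. It also shows that
the strict inequalities
\begin{equation}\label{eq:boot}
|X-x|<1,\qquad W<\varepsilon e^{L-\rho}\qquad\text{on }\D_t
\end{equation}
hold at $t=t_0$. The sets $\D_t$ are compact and shrink as $t$ increases.

Suppose that the weak form of \eqref{eq:boot} holds on $[t_0,t_1]$, where $t_1\le T-L$.
Then $|\rho-\varphi(x,t)|\le1$ on $\D_t$, which gives the first inequality in
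\eqref{eq:flat}. In particular, for $p\in\D_t$ and $t_0\le\tau\le t\le t_1$,
\[ W(p,\tau)\le e\varepsilon\,e^{-2(t-\tau)}. \]
Integrating $|\partial_tX|=|\Delta X|\le\sqrt{nW}$ and
$\partial_t\,d\!\Vol=-R\,d\!\Vol$ gives the rest of \eqref{eq:flat} on $[t_0,t_1]$. So
it suffices to rule out that $W=\varepsilon e^{L-\rho}$ at time $t_1>t_0$ at some
$p\in\D_{t_1}$.

\smallskip\noindent
\emph{Case 1: $\varphi(x(p),t_1)>L$.} Then $\Box(W-\varepsilon e^{L-\rho})\ge0$ at
$(p,t_1)$. However, \eqref{eq:rho} gives $\Box e^{-\rho}\ge(1-\lambda)e^{-\rho}$, and
$0<W\le e\varepsilon$ at this point. So the same quantity is at most
$C_1W^2-(1-\lambda)W<0$, a contradiction.

\smallskip\noindent
\emph{Case 2: $\varphi(x(p),t_1)=L$.} Then $W(p,t_1)\ge\varepsilon/e$. Let
$r\ge16N^2$ be a constant to be chosen, and suppose $L\ge r+4$. For $t\in[t_0,t_1]$ we
have $\rho(p,t)\ge L-1$. By \eqref{eq:rho} and Lemma \ref{lem:barrier}, $\alpha\ge1$ on
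the closed ball $\overline B_t(p,r)$, which therefore misses $\Gamma$. Lift $p$ to a
point $\tilde p$ of the cover $\Omega\times\R$ of $M\setminus\Gamma$. The balls
$B_t(\tilde p,r)$ are relatively compact in this cover.

We claim that these balls are not collapsed. Let $\eta=r/(8N)\ge2N$. By
\eqref{eq:hoffman2} there is $x'$ with $|x'-x(p)|\le r/8$ and $\ell(x',t_1)\ge L+\eta$.
On the Euclidean ball $U$ of radius $\eta/2$ about $x'$ we have
$\varphi(\cdot,t_1)\ge L+\eta/2-N\ge L$. Consider the set
\[ U\times\{|\theta-\theta(\tilde p)|\le r/4\}. \]
It lies over $\D_{t_1}$, within Euclidean distance $r/2$ of $\tilde p$. The metric
$g(t_0)$ is almost Euclidean on the convex set $\{\varphi(\cdot,t_0)\ge L\}\times\R$.
So our set is contained in $B_{t_0}(\tilde p,r)\subset B_t(\tilde p,r)$. By
\eqref{eq:flat},
\[ \Vol_{g(t)}B_t(\tilde p,r)\ge v_0r^n\qquad\text{for }t\in[t_0,t_1], \]
where $v_0=v_0(n,N)>0$ is independent of $r$ and $L$.

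If $L$ is large compared with $r$, then $W(\cdot,t_0)\le r^{-2}$ on
$B_{t_0}(\tilde p,r)$ by Lemma \ref{lem:initial}(iv). Corollary \ref{cor:local},
applied to each component of $X$, gives $W(p,t_1)\le C(n,N)r^{-2}$. We choose first $r$
so that this is less than $\varepsilon/e$, and then $L$. This is again a contradiction.
\end{proof}

\section{Polyhedral flows on long time intervals}\label{sec:long}

We now put the two halves of the area law together.

\begin{prop}\label{prop:main}
Let the family be $(N,T)$-admissible, let $L$ be as in Lemma \ref{lem:flat}, and let
$t_0<T-L$. Then the polyhedral flow exists on $[t_0,T-L]$. There is $C=C(n,N)$ such
that at each time $t$ in this interval:
\begin{enumerate}
\item[(i)] $\varphi(x,t)-3\le\alpha\le\mu\le\ell(x,t)+7$ on $\D_t$;
\item[(ii)] $X(M,t)$ is within Hausdorff distance $C$ of $P_t$, and for all $p,p'\in M$,
\[ |X(p,t)-X(p',t)|\le d_t(p,p')\le|X(p,t)-X(p',t)|+C; \]
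\item[(iii)] every unit ball has volume at least $1/C$, and $|\Rm|\le C+C/(t-t_0)$;
\item[(iv)] $|dX(v)|\ge\frac12|v|$ for horizontal $v$, wherever $\varphi(x,t)\ge L+1$.
\end{enumerate}
\end{prop}

\begin{proof}
We prove the estimates at all times $t\le T-L$ at which the flow exists. The curvature
bound in (iii) then shows that it exists up to $T-L$.

(i) Let $p\in\D_t$. Lemmas \ref{lem:barrier} and \ref{lem:flat} give
$\alpha(p,\tau)\ge\varphi(x(p),\tau)-3$ for all $\tau\in[t_0,t]$. This includes the
first inequality, and the second is in \eqref{eq:alpha}. By Lemma \ref{lem:gradient},
\[ |\nabla a|(p,\tau)\le e^{-2\alpha(p,\tau)}\le e^{-2(L-3)}e^{-4(t-\tau)}, \]
so the last term in Proposition \ref{prop:noose} is at most $1$. Since
$\Omega\subset P_{t_0}$, the point $x(p)$ is within distance $\ell(x(p),t_0)$ of
$\partial\Omega$. As $a<1$, Lemma \ref{lem:initial}(iii) gives
$\mu(p,t_0)\le\ell(x(p),t_0)+6$. Proposition \ref{prop:noose} now yields
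$\mu(p,t)\le\ell(x(p),t)+7$.

(ii) The main point is the following.

\smallskip\noindent
\textbf{Claim.} \emph{Every point of $M$ is within $g(t)$-distance $C$ of
$\D'_t=\{\varphi(x,t)\ge L+N+11\}$.}

\smallskip\noindent
\emph{Proof of Claim.} Apply \eqref{eq:hoffman2} with $d=L+2N+11\le2L$. Together with
Lemma \ref{lem:initial}(iii) and $d_t\le d_{t_0}$, this shows that $\D_t'$ is nonempty
and that the claim holds for points of $\D_t$.

Let $z\notin\D_t$, and take a shortest geodesic from $\D_t'$ to $z$, starting at
$o\in\D'_t$. It is horizontal because $\D'_t$ is $O(2)$-invariant. It has no interior
point on $\Gamma$, since rotating its initial part about such a point would produce a
shortest path with a corner. So $a$ is concave along it.

The geodesic contains a point $p$ with $\varphi(x(p),t)=L$, and
$d_t(o,p)=d_t(\D_t',p)\le C$. By (i),
\[ \alpha(o)\ge L+N+8,\qquad\alpha(p)\le L+N+7. \]
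Hence $a(o)-a(p)\ge c$ for some $c=c(n,N)>0$. By concavity, $a$ decreases at a rate of
at least $c/C$ beyond $p$. As $0\le a<1$, we find $d_t(p,z)\le C/c$. This proves the
claim.

\smallskip
The lower bound for $d_t$ in (ii) holds because $X$ is $1$-Lipschitz. For
$p,p'\in\D_t$ the upper bound follows from Lemma \ref{lem:initial}(iii) and
\eqref{eq:flat}, and the claim extends it to all points. Likewise, $X(M,t)$ is within
bounded Hausdorff distance of $x(\D_t)=\{\varphi(\cdot,t)\ge L\}$. This set lies in
$P_t$, and is $N(L+N)$-dense there by \eqref{eq:hoffman2}.

(iii) If $o\in\D'_t$, then the set $\{|x-x(o)|\le1\}$ lies in $\D_t$. It has diameter
at most $8$, and volume at least $c(n)>0$ by Lemma \ref{lem:flat}. The claim and the
Bishop--Gromov inequality give the volume bound. Theorem \ref{thm:perelman} then gives
the curvature bound.

(iv) Let $p$ be such a point and let $\xi\in\R^m$ be a unit vector. The path
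$\sigma\mapsto(x(p)+\sigma\xi,\theta(p))$, $\sigma\in[0,1]$, lies in $\D_t$ and has
length at most $1.01$. Along it, $\xi\cdot X$ increases by at least $0.98$ and
$|\nabla^2X|\le\frac1{100}$. Hence $|\nabla(\xi\cdot X)|\ge\frac12$ at $p$. These
gradients are horizontal and the horizontal space has dimension $m$, so (iv) follows.
\end{proof}

\section{Ancient and eternal flows}\label{sec:limit}

One limiting argument will serve for all three theorems.

\begin{prop}\label{prop:limit}
Let $\ell$ and $P_t$ be given by \eqref{eq:poly} for a finite or countable family.
Suppose that for each $t<T_\infty$ the set $P_t$ is nonempty, contains no line, and is
cut out by finitely many of the $\ell_i$. Let $\ell^j$ come from finite
$(N,T_j)$-admissible families with bounded polyhedra, where $T_j\to T_\infty$. Suppose
that on each compact subset of $\R^m$ we have $\ell^j=\ell$ for large $j$.

Then there is a complete Ricci flow on $(-\infty,T_\infty-L)$ satisfying the
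conclusions of Theorem \ref{thm:poly}, with $C=C(n,N)$.
\end{prop}

\begin{proof}
Let $(M_j,g_j(t))$ be the polyhedral flow of the $j$th family with $t_0=-j$, and let
$X^j$ be its coordinate map. Fix $t_*<T_\infty$ and a vertex $x_0$ of $P_{t_*}$. For
large $j$ choose $p_j\in M_j$ with label $x_0$. By Proposition \ref{prop:main}(iii) and
Hamilton's compactness theorem \cite{Ham95}, a subsequence of the pointed flows
converges smoothly to a complete flow $(M,g(t))$, $t<T_\infty-L$, with $\Rm\ge0$ and
$|\Rm|\le C$.

Fix $t<T_\infty-L$ and $x'\in P_{t+L}$. For large $j$, a point with label $x'$ belongs
to $\D_t$ and lies within distance $|x'-x_0|+6$ of $p_j$. So $X^j(p_j,t)$ is bounded.
The $1$-Lipschitz maps $X^j(\cdot,t)$ therefore subconverge to a map $M\to\R^m$ that
still satisfies Proposition \ref{prop:main}(ii). This gives
$\GH((M,g(t)),P_t)\le C$, after increasing $C$.

To prove that the curvature operator is positive, we use the vertex.

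\smallskip\noindent
\textbf{Claim.} \emph{For each sufficiently negative $t$ there is $c(t)>0$ with the
following property. For large $j$ there is a point of $(M_j,g_j(t))$, at bounded
distance from $p_j$, at which $\Rm\ge c(t)$ on $e_\theta\wedge e_\theta^\perp$.}

\smallskip\noindent
\emph{Proof of Claim.} After renumbering, $\ell_1,\dots,\ell_m$ vanish at $(x_0,t_*)$
and $\nu_1,\dots,\nu_m$ are linearly independent. Constants may now depend on these
vectors too. Put $H=2(t_*-t)$ and $z_i=(x_0-x)\cdot\nu_i$ for $i\le m$. The $z_i$ are
affine coordinates on $\R^m$, and
\[ \ell(x_0,t)=H,\qquad \ell(\cdot,t)\le H+\min_iz_i. \]
For small $\delta>0$ define
\[ S=\{\max_i|z_i|\le1/\delta\},\qquad
\psi=\frac1m\sum_{i=1}^me^{-\delta z_i}-\frac{\delta^2|z|^2}{100m}. \]
On the unit neighbourhood of $S$ we have $|D\psi|\le C\delta$ and
$D^2\psi\ge c\delta^2I$.

If $H$ is large, depending on $\delta$, and $j$ is large, then all points of $M_j$ with
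label in $S$ satisfy $\varphi(x,t)\ge L+1$. On this set consider
\[ u=e^{-\delta(\alpha-H)}. \]
By Proposition \ref{prop:main}(i) and \eqref{eq:flat},
\[ u-\psi(X^j)\ge e^{-4\delta}\max_ie^{-\delta z_i}-\psi(x)-C\delta
\ge\frac{\delta^2|z|^2}{100m}-C\delta. \]
Over $\partial S$ this is at least $\frac1{100m}-C\delta$. At $p_j$ we have
$\alpha\ge H-N-3$, and so $u-\psi(X^j)\le C\delta$ there. We fix $\delta$ so small,
independently of $H$ and $j$, that $u-\psi(X^j)$ must have an interior minimum.

At such a minimum, for horizontal unit vectors $v$, Proposition \ref{prop:main}(iv)
gives
\[ \nabla^2u(v,v)\ge\tfrac14c\delta^2-C\delta|\nabla^2X^j|\ge\tfrac18c\delta^2 . \]
The last step holds for all large $H$, by \eqref{eq:flat}. Now
$a=(1-e^{-2H}u^{2/\delta})^{1/2}$ is a concave and strictly decreasing function of $u$,
and $u$ is bounded below by a positive constant independent of $j$. Hence
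$\nabla^2a(v,v)\le-c(t)$, and the claim follows from \eqref{eq:sec}.

\smallskip
We pass to the limit. At every sufficiently negative time there is a unit tangent
vector $e$ of $M$ such that $\Rm$ preserves $e\wedge e^\perp$ and is positive on it.
This subspace then lies in the image of $\Rm$, and it generates $\mathfrak{so}(n)$ as a
Lie algebra. By Theorem \ref{thm:smp}, $\Rm>0$ everywhere at arbitrarily negative
times, and hence at all times.

If $P_t$ is bounded then $M$ is compact, so it is diffeomorphic to $M_j\cong S^n$.
Otherwise $M$ is noncompact with positive sectional curvature, so it is diffeomorphic
to $\R^n$ by \cite{GM69,CG72}.
\end{proof}

\begin{proof}[Proof of \textbf{Theorem \ref{thm:poly}}]
The polyhedra contain no line because the $\nu_i$ span $\R^m$. Form the $j$th family by
adding the $2m$ functions $j\pm x_l-2t$, $l=1,\dots,m$. Its polyhedra are bounded. Let
$T_j$ be the last time at which they are nonempty, so that $T_j\to T_P$. We have
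$\ell^j-\varphi^j\le\lambda^{-1}\log(k+2m)$. By Theorem \ref{thm:hoffman}, condition
\eqref{eq:hoffman} holds with a constant depending only on the normals. So these
families are $(N,T_j)$-admissible with $N=N(\nu_1,\dots,\nu_k)$, and Proposition
\ref{prop:limit} applies.
\end{proof}

\begin{proof}[Proof of \textbf{Theorem \ref{thm:eternal}}]
Let $\nu_1,\dots,\nu_m$ be the standard basis, let $\nu_{m+1}=m^{-1/2}(1,\dots,1)$, and
let all $h_i$ vanish. Every $P_t$ is nonempty and unbounded. Theorem \ref{thm:poly}
gives an eternal flow on $\R^n$ with uniformly bounded, positive curvature operator.

The set $P_0$ is an orthant. For $t<0$ we have $P_t=|t|Q$, where $Q=P_{-1}$ is an
orthant with its corner cut off. It has $m+1$ facets, since $2\nu_i$ satisfies the
$i$th constraint with equality and the others strictly.

Suppose that all time slices were isometric. Then $\GH(|t|Q,P_0)\le2C$ for all $t<0$.
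Since $P_0$ is a cone, rescaling gives $\GH(Q,P_0)=0$. So $(Q,0)$ is a pointed limit of
orthants with varying base points. Every such limit is isometric to
$\R^l\times[0,\infty)^{m-l}$ for some $l$. Isometric convex subsets of $\R^m$ are
congruent, so $Q$ would have at most $m$ facets. This is a contradiction.
\end{proof}

\begin{proof}[Proof of \textbf{Theorem \ref{thm:body}}]
If $\mathcal N$ is finite, use Theorem \ref{thm:poly} with all $h_i=0$. Otherwise
choose a dense sequence $(\nu_i)$ in $\mathcal N$. We will introduce the faces so
sparsely that only boundedly many of them compete at any point.

Choose $h_j\ge j$ inductively so that
\begin{equation}\label{eq:sparse}
h_j-\sum_{i\in I}c_ih_i>20j\Bigl(1+\sum_{i\in I}|c_i|\Bigr)
\end{equation}
whenever $I\subset\{1,\dots,j-1\}$, the vectors $(\nu_i)_{i\in I}$ are affinely
independent, and $\nu_j=\sum_Ic_i\nu_i$ with $\sum_Ic_i=1$. For each $j$ these are
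finitely many conditions. Let $\ell^k=\min_{i\le k}\ell_i$, with smoothing $\varphi^k$
and polyhedra $P^k_t$.

Call $i\le k$ \emph{active} at a point if $\ell_i-\ell^k\le20i$ there. For a relation
as above, the left-hand side of \eqref{eq:sparse} equals
$(\ell_j-\ell^k)-\sum_Ic_i(\ell_i-\ell^k)$. So the indices in $I\cup\{j\}$ are never
all active. The active normals at any point are therefore affinely independent, and
there are at most $m+1$ of them. Hence
\[ e^{\lambda(\ell^k-\varphi^k)}=\sum_{i\le k}e^{-\lambda(\ell_i-\ell^k)}
\le m+1+\sum_{i\ge1}e^{-i}\le m+2. \]

Since $Q$ is bounded, every unit vector has positive inner product with some $\nu_i$.
By compactness, finitely many $\nu_i$ suffice for this. So there are $k_0$ and
$\Lambda$ with
\[ \overline B(0,2|t|)\subset P^k_t\subset\overline B(0,\Lambda|t|)
\qquad\text{for }k\ge k_0,\ t\le-1. \]
Suppose $\ell^k(x,t)=-d<0$ with $t\le-1$. Then $|x|\le\Lambda(|t|+d/2)$, and
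$\frac{2|t|}{2|t|+d}\,x\in P^k_t$ by concavity of $\ell^k$. Thus
$\dist(x,P_t^k)\le\Lambda d/2$. The families with $k\ge k_0$ are therefore
$(N,-1)$-admissible, with $N$ independent of $k$.

Because $h_i\to\infty$, only finitely many $\ell_i$ matter on any compact set.
Proposition \ref{prop:limit} gives an ancient flow on $S^n$ with positive curvature
operator and $\GH((S^n,g(t)),P_t)\le C$. Finally, the compact sets
\[ |t|^{-1}P_t=\{x:x\cdot\nu_i\le2+h_i/|t|\text{ for all }i\} \]
decrease to $Q$ as $t\to-\infty$, so they converge to $Q$ in the Hausdorff distance.
\end{proof}

\appendix
\section{\textsl{A priori} estimates}

In the first three statements, $g(t)$, $t\in[t_0,t_1]$, is a Ricci flow on an
$n$-manifold. It need not be complete, but each ball $B_t(p,r)$ is assumed to be
relatively compact.

\begin{thm}[\textsc{Perelman} {\cite[Corollary 11.6]{Per02}}; see also
{\cite[Corollary 45.1]{KL08}}]\label{thm:perelman}
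If $\Rm\ge0$ and $\Vol_{g(t)}B_t(p,r)\ge v_0r^n$ for all $t$, then
$R\le C(n,v_0)\bigl(r^{-2}+(t-t_0)^{-1}\bigr)$ on $B_t(p,r/4)$.
\end{thm}

\begin{thm}[\textsc{Chen} {\cite[Theorem 3.1]{Che09}}]\label{thm:chen}
Suppose that $|\Rm|\le r^{-2}$ on $B_{t_0}(p,r)$ at time $t_0$, and that
$|\Rm|\le A/(t-t_0)$ on $B_t(p,r)$ for all $t$. Then $|\Rm|\le C(n,A)r^{-2}$ on
$B_t(p,r/2)$ for all $t$.
\end{thm}

\begin{cor}\label{cor:local}
In the situation of Theorem \ref{thm:perelman}, let $\Box f=0$ and $|\nabla f|\le1$. If
$R+|\nabla^2f|^2\le r^{-2}$ on $B_{t_0}(p,r)$ at time $t_0$, then
$R+|\nabla^2f|^2\le C(n,v_0)r^{-2}$ at $(p,t_1)$.
\end{cor}

\begin{proof}
Scale so that $r=1$. Theorem \ref{thm:perelman}, combined with Theorem \ref{thm:chen}
for $t\le t_0+1$, gives $|\Rm|\le C$ on $B_t(p,\frac18)$ for all $t$. Put
$Y=(8+|\nabla f|^2)|\nabla^2f|^2$. On these balls, \eqref{eq:bochner} and
\eqref{eq:hess} give
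\[ \Box Y\le-2|\nabla^2f|^4-16|\nabla^3f|^2+8|\nabla^2f|^2|\nabla^3f|+C|\nabla^2f|^2
\le-\tfrac1{100}Y^2+C. \]
By \cite[Lemma 8.3]{Per02}, $\Box d_t(p,\cdot)\ge-C$ in the barrier sense outside
$B_t(p,\frac1{32})$. So there is a cutoff $\chi$, a function of $d_t(p,\cdot)$, that
equals one on $B_t(p,\frac1{16})$, is supported in $B_t(p,\frac18)$, and satisfies
$\Box\chi\le C$ and $|\nabla\chi|^2\le C\chi$. At a positive maximum of $\chi Y$ with
$t>t_0$ we obtain $\frac1{100}\chi Y^2\le CY+C$. Since $Y\le9$ initially,
$\chi Y\le C$ throughout.
\end{proof}

\begin{thm}[\textsc{Hamilton} {\cite[\S8]{Ham86}}; see
{\cite[Chapter 12]{CCG08}} for the noncompact case]\label{thm:smp}
Let $g(t)$, $t\in[t_0,t_1]$, be a complete Ricci flow on a connected manifold, with
bounded curvature and $\Rm\ge0$. For $t>t_0$ sufficiently close to $t_0$, the image of
$\Rm$ is invariant under parallel transport and is a Lie subalgebra of
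$\Lambda^2\cong\mathfrak{so}(n)$. If $\Rm>0$ at one time, then $\Rm>0$ at all later
times.
\end{thm}

\begin{thm}[\textsc{Hoffman} \cite{Hof52}]\label{thm:hoffman}
Given $\nu_1,\dots,\nu_k\in\R^m$, there is $N<\infty$ such that every nonempty
polyhedron $P=\{x:x\cdot\nu_i\le c_i\text{ for all }i\}$ satisfies
$\dist(x,P)\le N\max_i(x\cdot\nu_i-c_i)_+$ for all $x\in\R^m$.
\end{thm}

\end{document}
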